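\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\ends}{end}

\begin{document}

\title[Longest cycles in percolated graphs]{Longest cycles in percolated dense graph sequences and in the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic length $L$ of the longest cycle after bond percolation with bounded average degree, at every density, on dense graphs and on the hypercube. If weighted graphs $G_n$ converge in the cut norm to an irreducible kernel $W$, and $G_n(\frac cn)$ is the percolated graph, then
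\[
L\left(G_n\left(\tfrac cn\right)\right)=n f(cW)+o_p(n),
\]
where $f(cW)$ is the value of a variational problem on the branching process of $cW$. In particular, the circumference of the Erd\H{o}s--R\'enyi graph $G(n,\frac cn)$ has a scaling limit $f(c)$ for every $c>1$, which was known for $c\ge 20$. The same constant governs the hypercube: its percolation with probability $\frac cd$ has circumference $2^df(c)+o_p(2^d)$. Hence the percolated hypercube contains a cycle of linear length throughout the supercritical regime.
\end{abstract}

\maketitle

\section{Introduction}

The circumference $L(G)$ of a graph $G$ is the length of its longest cycle. Ajtai, Koml\'os and Szemer\'edi \cite{AKS81} proved the conjecture of Erd\H{o}s that $G(n,\frac cn)$ contains a path of linear length for every $c>1$; see also \cite{FdlV}. Frieze \cite{Fr86} found the leading correction for large $c$, and the range where $c$ is close to $1$ was studied in \cite{Lu91,KW13}. The basic question is whether $L(G(n,\frac cn))/n$ converges. Anastos and Frieze \cite{AF21} proved that it does for sufficiently large $c$, and Anastos \cite{An23} extended this to $c\ge20$, where a central limit theorem is also known \cite{AEKP}. These proofs need a large and highly connected core. To the best of our knowledge, the question has remained open for $1<c<20$.

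Less is known for the hypercube $Q^d$ with edges retained with probability $\frac cd$. A giant component appears at $c=1$ \cite{AKS82,BKL}. For $c>1$, Erde, Kang and Krivelevich \cite{EKK} found a cycle of length $2^d/\mathrm{poly}(d)$ and raised the question of a cycle of linear length. Their bound was improved to order $2^d/(d\log d)$ in \cite{DEKK}. Anastos, Diskin, Erde, Kang, Krivelevich and Lichev \cite{ADEKKL} obtained a cycle of length $(1-\vep)2^d$ when $c$ is large in terms of $\vep$, confirming a conjecture stated in \cite{CEGKO}. We know of no linear lower bound that holds for all $c>1$, and of no value $c>1$ for which a limit was known to exist.

In this article we settle both problems. To a kernel $W$ we attach a number $f(W)$, defined by the Poisson branching process $X^W$. For dense graphs $G_n$ converging to an irreducible $W$, and for every $c>0$, we show that
\begin{equation}\label{eq:intro}
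L\left(G_n\left(\tfrac cn\right)\right)=nf(cW)+o_p(n),\qquad
L\left(Q^d\left(\tfrac cd\right)\right)=2^df(c)+o_p(2^d).
\end{equation}

Our contribution has two parts. The first formula gives the scaling limit for $G(n,\frac cn)$ at all densities, and it applies equally to quasi-random and to inhomogeneous dense hosts. The second shows that the hypercube has not only a cycle of linear length, but the same limiting constant as the complete graph. Along the way we prove that $f$ is continuous in the cut norm.

We now describe the obstacles and the ideas used to overcome them. Our dense setting and its local limit come from the work of Bayraktar, Chakraborty and Zhang \cite{BCZ} on the $k$-core, which builds on \cite{Ri08,BBCR}. There, tree densities transfer the problem from the percolated graph to $X^W$. A local quantity gives the upper bound, and irreducibility gives the lower bound once small exceptional sets are discarded. A long cycle is not a local object, so we replace it by a fractional packing of cycles. Such a packing is a weighted analogue of the $2$-core, and it can be found by peeling. The theorem of \cite{BCZ} needs a continuity assumption, because deleting a few edges can destroy a $k$-core. Our main step is to prove that no such collapse happens here. We mix a near-optimal packing with a small multiple of the $2$-core. Every branching vertex then absorbs a fixed amount of damage, and the peeling stops early. This allows us to set aside a small positive fraction of the vertices, cover the right number of the others by paths of any fixed length, and use the reserved vertices to join these paths. The hypercube is a poor expander, so there we join the paths in two rounds.

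Several other ingredients have a history. The relaxation of a cycle to a subgraph with degrees in $\{0,2\}$ underlies the cavity-method predictions of \cite{MS06}. Local approximation of matchings and linear programs appears in \cite{EL10,KMW}. Our rounding combines a gadget in the style of Tutte \cite{Tu54} with Edmonds' theorem \cite{Ed65}. The depth-first search is adapted from \cite{BKS}, and merging short paths into longer ones is also the strategy of \cite{ADEKKL}.

Section~\ref{sec:main} contains the statements and some remarks. The upper bounds are proved in Section~\ref{sec:upper} and the lower bounds in Section~\ref{sec:lower}.

\section{Main results and discussions}\label{sec:main}

A \emph{kernel} is a bounded symmetric measurable function $W:[0,1]^2\to[0,\infty)$. It is \emph{irreducible} if there is no set $A$ of measure in $(0,1)$ with $W=0$ a.e.\ on $A\times A^c$. The cut norm is $\|W\|_\square=\sup_{S,T}|\int_{S\times T}W|$.

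Let $G_n$ be a graph on $[n]$ with symmetric weights $a^n_{ij}\in[0,\bar a]$ and $a^n_{ii}=0$, where $\bar a$ is a constant. Let $W_{G_n}$ be the step kernel equal to $a^n_{ij}$ on $(\frac{i-1}n,\frac in]\times(\frac{j-1}n,\frac jn]$. We say that $G_n$ converges to $W$ if $\|W_{G_n}-W\|_\square\to0$. The random graph $G_n(\frac cn)$ contains each edge $ij$ independently with probability $\min\{ca^n_{ij}/n,1\}$. The random graph $Q^d(p)$ contains each edge of the hypercube on $\{0,1\}^d$ independently with probability $p$. We write $Y_n=o_p(b_n)$ if $Y_n/b_n\to0$ in probability, and \emph{whp} means with probability tending to one.

In the branching process $X^W$, the root $o$ has a uniform type in $[0,1]$. The types of the children of a particle of type $x$ form a Poisson process with intensity $W(x,y)\,dy$, independently for different particles. We regard $X^W$ as a rooted tree.

Let $y$ be a non-negative weighting of the edges of a locally finite graph. Put $|y|=\sum_ey_e$ and
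\[
s_v(y)=\sum_{e\ni v}y_e,\qquad b_v(y)=\max_{e\ni v}\big(2y_e-s_v(y)\big),\qquad
\delta_v(y)=(s_v(y)-2)_++(b_v(y))_+,
\]
with $b_v=0$ at isolated vertices. The function $b_v$ is subadditive and positively homogeneous. Changing one weight at $v$ by $a$ changes $b_v$ by at most $|a|$. We call $y$ \emph{balanced} if $b_v(y)\le0$ for all $v$, and \emph{admissible} if $\delta_v(y)=0$ for all $v$. The indicator of a cycle is admissible.

A \emph{local rule} assigns to each edge of each locally finite graph a weight in $[0,1]$ that depends only on the isomorphism type of a ball of fixed radius around that edge. Define
\begin{equation}\label{eq:f}
f_\lambda(W)=\sup_{\text{local rules }y}\ \E_{X^W}\Big[\tfrac12s_o(y)-\lambda\,\delta_o(y)\Big],\qquad f(W)=\inf_{\lambda>0}f_\lambda(W).
\end{equation}
Then $0\le f(W)\le1$. We write $f(c)$ for the value at the constant kernel $c$, whose branching process has Poisson$(c)$ offspring.

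\begin{thm}\label{thm:dense}
Suppose that $G_n$ converges to an irreducible kernel $W$. For every $c>0$,
\[
L\left(G_n\left(\tfrac cn\right)\right)=nf(cW)+o_p(n).
\]
The same formula holds for the length of the longest path.
\end{thm}

\begin{thm}\label{thm:cube}
For every $c>0$, as $d\to\infty$,
\[
L\left(Q^d\left(\tfrac cd\right)\right)=2^df(c)+o_p(2^d).
\]
The same formula holds for the length of the longest path.
\end{thm}

Multiplying the weights by $c$ reduces Theorem~\ref{thm:dense} to the case $c=1$, and we prove it in that case. Its proof also gives the following statement about branching processes.

\begin{prop}\label{prop:cont}
If $W_j$ are uniformly bounded kernels and $\|W_j-W\|_\square\to0$, then $f(W_j)\to f(W)$.
\end{prop}

\begin{cor}\label{cor:gnp}
For every $c>0$, $L(G(n,\frac cn))/n\to f(c)$ in probability. The function $f$ is continuous, vanishes on $(0,1]$ and is positive on $(1,\infty)$.
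\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:dense} to complete graphs, and Proposition~\ref{prop:cont} to constant kernels. For $c\le1$ the largest component of $G(n,\frac cn)$ has $o_p(n)$ vertices. For $c>1$ there is whp a path of linear length \cite{AKS81}.
\end{proof}

\begin{rmk}
If $\int W(x,y)\,dy=1$ for a.e.\ $x$, then $X^{cW}$ has Poisson$(c)$ offspring and $f(cW)=f(c)$. So all dense sequences with an irreducible regular limit, including the quasi-random ones, have the limit $f(c)$ after normalization. Irreducibility cannot be dropped: the union of two disjoint cliques has the same branching process as one clique but only half the normalized circumference.
\end{rmk}

\begin{rmk}
For $c\ge20$, the number $f(c)$ must agree with the limit in \cite{AF21,An23}. For smaller $c$ we have only the variational formula \eqref{eq:f}. We obtain neither a closed form nor a rate of convergence.
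\end{rmk}

\section{Proof of the upper bounds}\label{sec:upper}

We first identify the local limits of our random graphs. We then show that a penalized relaxation of the longest cycle problem is solved, up to a small error, by a local rule.

\subsection{Local convergence}
Let $H_n$ be deterministic finite graphs. To simplify notation we let $n\to\infty$ denote the number of vertices, even if it runs through a subsequence. We write $H_n\to X^W$ if the average degree tends to $\int W$ and, for each $r$, the ball of radius $r$ around a uniform vertex converges in law to the first $r$ generations of $X^W$.

The degrees are then uniformly integrable. Consequently
\begin{equation}\label{eq:local}
\frac1n\sum_v\phi(H_n,v)\to\E\,\phi(X^W,o)
\end{equation}
whenever $\phi$ depends on a ball of fixed radius and $|\phi(H,v)|\le C(1+\deg v)$. In particular, for fixed $g$ only $o(n)$ edges lie on cycles of length at most $g$.

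We use the following result from \cite[Section~3]{BCZ}, which is proved there by expanding in tree densities.
\begin{itemize}
\item[(B)] If uniformly bounded kernels $W_n$ converge to $W$ in the cut norm, then for each $r$ the first $r$ generations of $X^{W_n}$ converge in law to those of $X^W$.
\end{itemize}

\begin{lem}\label{lem:local}
If $G_n$ converges to $W$, then $G_n(\frac1n)\to X^W$ in probability. Likewise $Q^d(\frac cd)\to X^c$ in probability. In both models, the balls of fixed radius around two distinct vertices are asymptotically independent, uniformly in the two vertices.
\end{lem}

\begin{proof}
In both models the edge probabilities $q_{uv}$ satisfy $\sum_vq_{uv}\le C$ and $q_*:=\max q_{uv}\to0$. Consider the branching process whose types are vertices and in which type $u$ has Poisson$(q_{uv})$ children of type $v$. Its first $r+1$ generations have bounded expected size.

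Explore the balls around one or two given vertices, and compare them with independent copies of this process. At each explored vertex, replacing Bernoulli by Poisson variables costs at most $Cq_*$ in total variation. Each vertex seen earlier is hit again with probability at most $q_*$. So the coupling succeeds with probability $1-o(1)$, uniformly in the roots. By Chebyshev's inequality the empirical law of the balls is concentrated.

For the hypercube the comparison process is $X^c$. For $G_n(\frac1n)$ with a uniform root it is $X^{W_{G_n}}$, and (B) applies. Finally, the number of edges is a sum of independent indicators with the required mean.
\end{proof}

Every subsequence of our random graphs therefore has a further subsequence along which the convergence is almost sure. Thus a property that holds for large $n$ in every deterministic sequence $H_n\to X^W$ holds whp in the corresponding random model.

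\subsection{A local algorithm}
For a finite graph $H$ and $y\in[0,1]^{E(H)}$, let
\[
\Phi_\lambda(y)=|y|-\lambda\sum_v\delta_v(y)=\sum_v\big(\tfrac12s_v(y)-\lambda\delta_v(y)\big).
\]

\begin{prop}\label{prop:upper}
If $H_n\to X^W$, then $\limsup_n\frac1n\max_y\Phi_\lambda(y)\le f_\lambda(W)$ for every $\lambda>0$.
\end{prop}

\begin{proof}
The function $\Phi_\lambda$ is concave. When $b_v>0$, the heaviest edge at $v$ is unique. Let $\sigma_{v,e}$ be $1$ for that edge and $-1$ for the other edges at $v$. Then
\[
\nabla_e(y)=1-\lambda\sum_{v\in e}\big(\one\{s_v>2\}+\sigma_{v,e}\one\{b_v>0\}\big)
\]
is a supergradient, and its entries are bounded in absolute value by $\Lambda=1+4\lambda$.

Fix $J\ge 1$ and put $\alpha=1/(\Lambda\sqrt J)$. Start from $y^0=0$, and obtain $y^{j+1}$ by truncating each entry of $y^j+\alpha\nabla(y^j)$ to $[0,1]$. If $y^*$ is a maximizer, then
\[
\|y^{j+1}-y^*\|_2^2\le\|y^j-y^*\|_2^2-2\alpha\big(\Phi_\lambda(y^*)-\Phi_\lambda(y^j)\big)+\alpha^2\Lambda^2e(H_n).
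\]
Sum over $j<J$ and use concavity. The average $\bar y$ of $y^0,\dots,y^{J-1}$ satisfies
\[
\Phi_\lambda(y^*)\le\Phi_\lambda(\bar y)+\Lambda e(H_n)/\sqrt J .
\]
The weighting $\bar y$ is given by a local rule that depends only on $\lambda$ and $J$. By \eqref{eq:local}, $\limsup\Phi_\lambda(\bar y)/n\le f_\lambda(W)$. Now let $J\to\infty$.
\end{proof}

\subsection{Completing the proof of the upper bounds}
If $y$ is the indicator of a path or a cycle, then $\Phi_\lambda(y)\ge|y|-2\lambda$. By Proposition~\ref{prop:upper}, when $H_n\to X^W$ all paths and cycles have length at most $(f_\lambda(W)+o(1))n$. Taking the infimum over $\lambda$ and applying Lemma~\ref{lem:local} proves the upper bounds in Theorems~\ref{thm:dense} and~\ref{thm:cube}.\qed

\section{Proof of the lower bounds}\label{sec:lower}

Let $C^*(H)$ be the maximum of $|y|$ over admissible weightings of $H$. In Subsections~\ref{sub:round} and~\ref{sub:peel} we prove the following two statements.

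\begin{prop}\label{prop:stable}
For every $\vep>0$ there is $\mu=\mu(\vep,W)>0$ with the following property. If $H_n\to X^W$ and $n$ is large, then $C^*(H_n-D)\ge(f(W)-\vep)n$ for every set $D$ of at most $\mu n$ edges.
\end{prop}

\begin{prop}\label{prop:paths}
For every $\vep>0$ there is $\mu=\mu(\vep,W)>0$ with the following property. Let $H_n\to X^W$ and let $\ell\ge2$ be fixed. If $n$ is large, then for every set $R$ of at most $\mu n$ vertices, $H_n-R$ contains disjoint paths of $\ell$ vertices each that cover at least $(f(W)-\vep)n$ vertices.
\end{prop}

It is essential that $\mu$ does not depend on $\ell$. In Subsections~\ref{sub:join}--\ref{sub:cube} we use the set $R$ to join the paths.

\subsection{Rounding}\label{sub:round}
For a graph $F$, let $\ends(F)$ be the number of vertices of degree one.

\begin{lem}\label{lem:round}
Let $H$ have $n$ vertices and no cycle of length at most $g$, where $g\ge3$. Let $y\in[0,1]^{E(H)}$ satisfy $s_v(y)\le2$ for all $v$. For every $M\ge1$, there is a subgraph $F$ of maximum degree at most $2$ with
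\[
e(F)-M\ends(F)\ge|y|-2M\Big(\sum_v(b_v(y))_++\frac{3(n+e(H))}g\Big).
\]
\end{lem}

\begin{proof}
Write $i_v=(b_v(y))_+$ and $t_v=s_v+i_v\le2$. Give $v$ an extra dummy edge of weight $i_v$. The weights at $v$ now sum to $t_v$, and each is at most $t_v/2$. Hence there is a random set $I_v$ of edges at $v$ that is empty with probability $1-t_v/2$, has two elements otherwise, and contains each edge with probability equal to its weight.

Build a graph $\Gamma$ with two nodes $v_1,v_2$ for each vertex $v$, and two nodes $e_u,e_v$ for each edge $e=uv$ of $H$. Its edges and their weights are
\[
q(v_1v_2)=1-t_v/2,\qquad q(e_ue_v)=1-y_e,\qquad q(v_1e_v)=q(v_2e_v)=y_e/2 .
\]
The total weight is $1$ at each node $e_v$, and $1-i_v/2$ at each of $v_1,v_2$.

We claim that $(1-\frac1g)q$ lies in the matching polytope of $\Gamma$. By Edmonds' theorem \cite{Ed65}, it suffices to check that every odd set $S$ of nodes spans weight at most $(|S|-1)/2$. For $|S|\ge g$ this follows from the factor $1-\frac1g$.

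Suppose that $|S|<g$. The vertices $v$ for which $S$ contains $v_1$, $v_2$ or some $e_v$ induce a forest in $H$. Proceeding along this forest, couple their sets $I_v$ so that each edge $uv$ of the forest lies in both of $I_u,I_v$ or in neither. If $I_v=\emptyset$, match $v_1$ to $v_2$. Otherwise assign the two elements of $I_v$ to $v_1,v_2$ in random order, and match each of these nodes to the corresponding $e_v$, unless its element is the dummy edge. Match $e_u$ to $e_v$ for each forest edge $e\notin I_u$. This random matching has marginals $q$ on the edges inside $S$, which proves the claim.

Take a random matching of $\Gamma$ with marginals $(1-\frac1g)q$, and let $U$ be the number of nodes it leaves uncovered. Then
\[
\E U\le\sum_vi_v+2(n+e(H))/g .
\]
Let $F$ consist of the edges $e=uv$ for which both $e_u$ and $e_v$ are matched to vertex nodes. Its maximum degree is at most $2$. If $e_v$ is matched to a vertex node and $e\notin F$, then $e_u$ is uncovered. Therefore $\E\,e(F)\ge(1-\frac1g)|y|-\frac12\E U$.

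If $v$ has degree one in $F$, then its second node is either uncovered or matched to some $e_v$ with $e_u$ uncovered. So $\ends(F)\le U$. Since $|y|\le n$, the stated inequality holds in expectation, and thus for some outcome.
\end{proof}

\subsection{Proof of Propositions~\ref{prop:stable},~\ref{prop:paths} and~\ref{prop:cont}}\label{sub:peel}
The next lemma is the weighted version of peeling a graph down to its $2$-core. Part (ii) says that peeling cannot use up more slack than the imbalance it started with.

\begin{lem}\label{lem:peel}
For every non-negative weighting $z$ of a finite graph $H$, there are a balanced weighting $0\le z'\le z$ and a vertex set $A$ such that
\begin{enumerate}[(i)]
\item $z'=z$ on all edges that do not meet $A$;
\item $\sum_{v\in A}b_v(z)\ge0$;
\item every component of $H[A]$ contains a vertex $v$ with $b_v(z)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
While some $b_v$ is positive, choose $v$ with the largest $b_v$ and lower the heaviest edge at $v$ by $b_v$. We say that $v$ \emph{sends} this amount to the other endpoint. Afterwards $b_v=0$, and the value of $b$ at the other endpoint has risen by at most the amount sent. The weights decrease to a limit $z'$. If the process is infinite, the amounts sent tend to zero, so $z'$ is balanced in either case.

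Let $A$ be the set of vertices that ever send. Then (i) is clear. A vertex sends for the first time only if $b_v(z)>0$ or a neighbour has sent before, which gives (iii).

For (ii), stop at a finite time by which every vertex of $A$ has sent. Let $a_v$ and $r_v$ be the totals sent and received by $v$ up to then. Considering the last time at which $v\in A$ sent, we get $a_v\le b_v(z)+r_v$. Sum over $A$ and use $\sum_{v\in A}r_v\le\sum_{v\in A}a_v$.
\end{proof}

Let $B_\infty$ be the set of vertices of $X^W$ at which three edge-disjoint infinite paths start.

\begin{lem}\label{lem:tree}
Almost surely, the component of $o$ in $X^W-B_\infty$ is finite (it is empty if $o\in B_\infty$).
\end{lem}

\begin{proof}
Suppose $W\le\bar a$. The survival probability $\rho(x)$ from type $x$ satisfies $1-\rho(x)\ge e^{-\bar a}$. Start the process from any type, and let $N_j$ be the number of particles in generation $j$ with infinitely many descendants. Given the first $j$ generations, the probability of $N_j=0$ is $P_j=\prod(1-\rho)$, the product being over generation $j$. The conditional probability of $N_j=1$ is
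\[
P_j\sum\frac{\rho}{1-\rho}\le e^{\bar a}P_j\log\frac1{P_j}.
\]
By L\'evy's zero-one law, $P_j$ tends to $0$ or $1$ almost surely. So $\P(N_j=1)\to0$, and the probability of exactly one infinite line of descent is zero.

Apply this to the descendants of every particle. Almost surely, along every infinite path from $o$, other infinite paths branch off at infinitely many vertices. The second such vertex belongs to $B_\infty$. K\"onig's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Write $f=f(W)$ and let $\vep\in(0,1)$. We prove the statement with $9\vep$ in place of $\vep$.

\medskip\noindent\textbf{Step I: the constants.}
By Lemma~\ref{lem:tree}, choose $t$ and $Q$ so that with probability greater than $1-\vep$, the component of $o$ in $X^W-B_\infty$ has at most $t$ vertices and the ball of radius $2t$ around $o$ has at most $Q$ vertices. Since $\deg o$ has a finite second moment, we can choose an integer $K\ge1$ such that
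\[
\E\big[\deg o\cdot\one\{\deg o>K\}\big]\le\mu:=\frac{\vep^2}{100QK}.
\]
Put $\eta=\vep/K$.

Call an edge \emph{marked} if it is the middle edge of a path with $2r+1$ edges, and let $x$ be the indicator of the marked edges. Call a vertex \emph{loose} if it meets exactly one marked edge. Let $B$ be the set of vertices that meet at least three. In $X^W$, as $r\to\infty$, the marked edges decrease to the edges lying on doubly infinite paths. So we can fix $r$ with $\P(o\text{ is loose})<\mu$. Also $B\supseteq B_\infty$ in $X^W$.

Call a vertex of $H_n$ \emph{tame} if its component in $H_n-B$ has at most $t$ vertices and its ball of radius $2t$ has at most $Q$ vertices. By \eqref{eq:local}, for large $n$:
\begin{itemize}
\item at most $\vep n$ vertices are not tame;
\item at most $\mu n$ vertices are loose;
\item at most $2\mu n$ edges meet a vertex of degree greater than $K$.
\end{itemize}

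\medskip\noindent\textbf{Step II: a subgraph with few ends.}
We claim that for large $n$ there is $F\subseteq H_n$ of maximum degree at most $2$ with
\begin{equation}\label{eq:F}
e(F)\ge(f-\vep)n,\qquad\ends(F)\le\mu n .
\end{equation}
For any $\lambda$, the definition \eqref{eq:f} gives a local rule $y$ with $\E[\frac12s_o-\lambda\delta_o]\ge f-\vep/2$. On $H_n$ this rule satisfies $|y|\ge(f-\vep/2-o(1))n$ and $\sum_v\delta_v(y)\le Cn/\lambda$ for large $n$, where $C$ depends only on $W$.

Lower the weights by a total of at most $\sum_v\delta_v(y)$ so that $s_v\le2$ everywhere. Then delete the $o(n)$ edges on cycles of length at most $g$. Afterwards $\sum_v(b_v)_+\le3Cn/\lambda+o(n)$. Apply Lemma~\ref{lem:round} with $M=2/\mu$, taking $\lambda$ and $g$ large. It gives $F$ with $e(F)-M\ends(F)\ge(f-\vep)n$. Since $e(F)\le n$, this implies \eqref{eq:F}.

\medskip\noindent\textbf{Step III: mixing and peeling.}
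Let $D^*$ consist of $D$ and the edges meeting a vertex of degree greater than $K$, so $|D^*|\le3\mu n$. Define $z=\one_F+\eta x$ outside $D^*$, and $z=0$ on $D^*$. Then $s_v(z)\le2+\vep$ for all $v$. By the properties of $b_v$,
\[
b_v(z)\le\beta_v-\eta\one\{v\in B\},\qquad
\beta_v:=\one\{\deg_Fv=1\}+\one\{v\text{ is loose}\}+2\deg_{D^*}v .
\]
The $\beta_v$ are non-negative integers whose sum is at most $14\mu n$.

Take $z'$ and $A$ from Lemma~\ref{lem:peel}. By (ii), $\eta|A\cap B|\le14\mu n$. So the set $A_0=(A\cap B)\cup\{v:b_v(z)>0\}$ satisfies
\[
|A_0|\le28\mu n/\eta\le\vep n/Q .
\]
By (iii), every $v\in A$ is joined to $A_0$ by a path in $A$. Until this path first reaches $A_0$, it stays in the component of $v$ in $H_n-B$. Hence every tame vertex of $A$ is within distance $t$ of $A_0$. Any one vertex is within distance $t$ of at most $Q$ tame vertices. Therefore $|A|\le Q|A_0|+\vep n\le2\vep n$.

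Finally, (i) gives
\[
|z'|\ge e(F)-|D^*|-3|A|\ge(f-8\vep)n .
\]
The weighting $z'/(1+\vep)$ is admissible, vanishes on $D$, and has total weight at least $(f-9\vep)n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paths}]
Let $\mu_0$ be given by Proposition~\ref{prop:stable} for $\vep/2$. By uniform integrability of the degrees, there is $\mu=\mu(\vep,W)>0$ such that for large $n$ any $\mu n$ vertices meet at most $\mu_0n/2$ edges.

Given $\ell$ and $R$, fix a large $g$. Let $D$ consist of the edges that meet $R$ or lie on a cycle of length at most $g$. For large $n$ we have $|D|\le\mu_0n$. So $H_n-D$ has an admissible weighting of total weight at least $(f(W)-\vep/2)n$. Lemma~\ref{lem:round} with $M=\ell$ gives $F\subseteq H_n-D$ with
\[
e(F)-\ell\ends(F)\ge(f(W)-\vep/2)n-6\ell(n+e(H_n))/g .
\]
The non-trivial components of $F$ are $\ends(F)/2$ paths and at most $n/g$ cycles. Cutting them into paths of $\ell$ vertices loses fewer than $\ell$ vertices per component. The result follows if $g$ is large enough in terms of $\ell$, $\vep$ and $W$.
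\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cont}]
Propositions~\ref{prop:upper} and~\ref{prop:stable} show that $C^*(H_n)/n\to f(W)$ whenever $H_n\to X^W$. Each $W_j$ is a limit of weighted graphs. By Lemma~\ref{lem:local} we can therefore choose a graph $H^j$, with $n_j\ge j$ vertices, for which the following three quantities are at most $1/j$:
\begin{itemize}
\item $|C^*(H^j)/n_j-f(W_j)|$;
\item the difference between its average degree and $\int W_j$;
\item the total variation distance between its ball of radius $j$ around a uniform vertex and that of $X^{W_j}$ around $o$.
\end{itemize}
By (B), $H^j\to X^W$. Hence $f(W_j)\to f(W)$.
\end{proof}

\subsection{Joining paths}\label{sub:join}
From now on, $1/\vep\ge4$ is an integer and $\ell$ is a multiple of $1/\vep$. Let $\cP$ be a family of $m$ disjoint paths with $\ell$ vertices each. The first $\vep\ell$ and the last $\vep\ell$ vertices of a path are its two \emph{ports}. Once the path is oriented, we call them its \emph{entrance} and its \emph{exit}. A \emph{link} is a path whose ends lie in ports and whose inner vertices lie on no path of $\cP$.

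\begin{lem}\label{lem:join}
Orient the paths of $\cP$, and let $a,q\ge1$ be integers. Suppose that for any two disjoint subfamilies of size $a$, and any set $U$ of at most $qm$ vertices, there is a link from an exit of the first subfamily to an entrance of the second with at most $q$ inner vertices, none of them in $U$. Then the circumference is at least $(m-4a)(1-2\vep)\ell$.
\end{lem}

\begin{proof}
Assume $m>4a$. We run a depth-first search in which each path is new, on the stack, or finished. Let $U$ be the set of inner vertices of all links used so far. If the stack is empty, push a new path. Otherwise, look for a link with at most $q$ inner vertices, avoiding $U$, from the exit of the top path to the entrance of a new path. If there is one, push that new path. If not, declare the top path finished.

At all times $|U|\le qm$. Since $U$ only grows, no such link ever leads from a finished path to a new path. Each step lowers the number of new paths minus the number of finished paths by one, so at some time these two numbers are equal. By hypothesis both are then less than $a$, and the stack holds more than $m-2a$ paths.

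Apply the hypothesis once more, to the last $a$ and the first $a$ paths on the stack. The resulting link closes a cycle. This cycle contains all non-port vertices of at least $m-4a$ paths.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:dense}}\label{sub:dense}
Fix $\vep$, and let $\mu$ be given by Proposition~\ref{prop:paths}. Let $R=R_n$ be the set of multiples of $\lceil1/\mu\rceil$ in $[n]$, and put $\eta=1/\lceil1/\mu\rceil$. The weight of a walk in $G_n$ is the product of the weights of its edges.

\begin{lem}\label{lem:walks}
There is an integer $k$ such that the following holds for all $n\ge k$. Let $A,B,U\subseteq[n]$ satisfy $|A|,|B|\ge\vep^2n$ and $|U|\le n/k$. Then for some $2\le j\le k$, the walks of length $j$ from $A$ to $B$ with all inner vertices in $R\setminus U$ have total weight at least $n^{j+1}/k$.
\end{lem}

\begin{proof}
Suppose not, and take a counterexample for each $k$. Identify vertex sets with unions of intervals in $[0,1]$. Along a subsequence, $\one_A\to\phi$ and $\one_B\to\psi$ weakly in $L^2$, where $\phi,\psi\ge0$ have integrals at least $\vep^2$. Also $\one_{R\setminus U}\to\eta$ weakly.

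Let $T_n$ and $T$ be the integral operators with kernels $W_{G_n}$ and $W$. Suppose that uniformly bounded functions $u_n\ge0$ converge weakly to $u$. Then $Tu_n\to Tu$ in $L^2$, because $T$ is compact. The functions $(T_n-T)u_n$ are uniformly bounded and tend to zero in $L^1$, by convergence in the cut norm. So $T_nu_n\to Tu$ in $L^2$, and hence $\one_{R\setminus U}T_nu_n\to\eta Tu$ weakly. By induction, for each fixed $j\ge2$,
\[
\big\langle\one_A,T_n(\one_{R\setminus U}T_n)^{j-1}\one_B\big\rangle\to\eta^{j-1}\langle\phi,T^j\psi\rangle .
\]
The left side is the total weight of the walks divided by $n^{j+1}$. Thus $\langle\phi,T^j\psi\rangle=0$ for all $j\ge2$.

Let $S=\bigcup_{j\ge2}\{T^j\psi>0\}$. Irreducibility gives $T1>0$ a.e., so $S$ has positive measure. Moreover $W=0$ a.e.\ on $S^c\times S$, so $S$ has full measure. This forces $\phi=0$, a contradiction.
\end{proof}

Let $\ell$ be a large constant, chosen below. Expose the edges of $G_n(\frac1n)$ that do not meet $R$. By Proposition~\ref{prop:paths} and Lemma~\ref{lem:local}, whp they contain a family $\cP$ of $m\le n/\ell$ disjoint paths of $\ell$ vertices with $m\ell\ge(f(W)-\vep)n$. Orient these paths and put $a=\lceil\vep n/\ell\rceil$.

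Fix two disjoint subfamilies of size $a$. Let $A$ be the union of the exits of the first, and $B$ the union of the entrances of the second. Fix also a set $U$ with $|U|\le n/k$, and take $j$ from Lemma~\ref{lem:walks}. Let $Y$ count the links of length $j$ from $A$ to $B$ in $G_n(\frac1n)$ with inner vertices in $R\setminus U$. All their edges meet $R$, so they are still unexposed. Walks with a repeated vertex have total weight $O(n^j)$. Hence $\E Y\ge n/(2k)$ for large $n$.

Janson's inequality \cite[Theorem~2.18]{JLR} states that $\P(Y=0)\le\exp(-(\E Y)^2/\bar\Delta)$. Here $\bar\Delta$ sums, over ordered pairs of potential links that share an edge (equal pairs included), the probability that both are present. The union of such a pair is a connected graph of bounded size. So $\bar\Delta\le C(k,\bar a)n$, and
\[
\P(Y=0)\le e^{-3\alpha n}
\]
for some $\alpha>0$ that does not depend on $\ell$.

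Choose $\beta\in(0,1/k)$ so that, for large $n$, there are at most $e^{\alpha n}$ sets $U$ with $|U|\le\beta n$. Then choose $\ell$ so that $k/\ell\le\beta$ and $4^{1/\ell}\le e^\alpha$. There are at most $4^m\le e^{\alpha n}$ pairs of subfamilies. By the union bound, whp the hypothesis of Lemma~\ref{lem:join} holds with $q=k$. We obtain
\[
L\left(G_n\left(\tfrac1n\right)\right)\ge(m\ell-4a\ell)(1-2\vep)\ge(f(W)-8\vep)n
\]
whp. Since $\vep$ is arbitrary, the theorem follows.\qed

\subsection{Completing the proof of Theorem~\ref{thm:cube}}\label{sub:cube}
By Corollary~\ref{cor:gnp} we may assume $c>1$. Put $N=2^d$, and call an edge \emph{open} if it lies in $Q^d(\frac cd)$. We use two known facts about the hypercube.
\begin{itemize}
\item[(H1)] A set $S$ of vertices of $Q^d$ spans at most $|S|\log_2|S|$ edges \cite{Ha76}.
\item[(H2)] Let $c'>1$ be a constant close enough to $1$, and let $\theta>0$ be the survival probability of $X^{c'}$. Whp the largest component $\cG$ of $Q^d(\frac{c'}d)$ is unique and has $(\theta+o(1))2^d$ vertices \cite{AKS82,BKL}. Moreover, there is an integer $\gamma\ge1$ such that whp every $S\subseteq\cG$ with $|S|\le|\cG|/2$ has at least $d^{-\gamma}|S|$ neighbours in $\cG\setminus S$ in the percolated graph \cite{EKK}.
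\end{itemize}
Fix $c'\in(1,c)$ and $\gamma$ as in (H2).

\medskip\noindent\textbf{Step I: reserving vertices.}
Fix $\vep$, and let $\mu$ be given by Proposition~\ref{prop:paths}. Choose $k\ge1$ with $3\cdot2^{-k}\le\mu$, and put $\eta=2^{-k-1}$. Write the vertices as $(u,w)\in Q^k\times Q^{d-k}$.

Take $g_1,\dots,g_{d-k}\in\mathbb F_2^k$ in which every vector appears at least $\lfloor(d-k)2^{-k}\rfloor$ times. Give $w$ the label $\sum_iw_ig_i$. For large $d$, each label has density $2^{-k}$, and every $w$ has at least $\eta d$ neighbours with any prescribed label. Fix two distinct labels $\omega_1,\omega_2$ and set
\[
Z=\{(u,w):u=0\},\qquad R_i=\{(u,w):u\ne0,\ w\text{ has label }\omega_i\}.
\]
These three disjoint sets contain at most $\mu N$ vertices in total. Let $V_0$ be the set of the remaining vertices. We expose four disjoint sets of edges in turn: those inside $V_0$, those between $V_0$ and $R_1$, those inside $Z$, and those meeting $R_2$.

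Put
\[
\zeta=\eta\vep^2/8,\qquad\pi=(1-e^{-c\zeta/4})^2,\qquad\kappa=2\gamma+k+5,
\]
and fix a multiple $\ell$ of $1/\vep$ with $\ell>100/(\pi\zeta)$. By Proposition~\ref{prop:paths}, whp the open edges inside $V_0$ contain a family $\cP$ of $m\le N/\ell$ disjoint paths of $\ell$ vertices with $m\ell\ge(f(c)-\vep)N$.

\medskip\noindent\textbf{Step II: paths of polynomial length.}
Call a pair $(X_1,X_2)$ of disjoint unions of ports \emph{rich} if at least $\zeta N/2$ vertices of $R_1$ have at least $\zeta d/4$ neighbours of $Q^d$ in each of $X_1$ and $X_2$. Each such vertex has open edges to both sets with probability at least $\pi$, independently of the others. By Chernoff's bound, the probability that fewer than $\pi\zeta N/4$ of them do so is at most $e^{-\pi\zeta N/16}$. There are at most $9^m$ pairs, and $m<\pi\zeta N/100$. So whp
\begin{equation}\label{eq:rich}
\text{for every rich pair, more than $m$ vertices of $R_1$ have open edges to both sets.}
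\end{equation}

A \emph{chain} is a sequence of distinct paths of $\cP$, each with an orientation, in which the exit of each path is joined to the entrance of the next by two open edges through a vertex of $R_1$. These middle vertices must be distinct. Put $J=d^{\kappa+1}$, and take a maximal family of vertex-disjoint chains of $J$ paths each. We claim that under \eqref{eq:rich}, for large $d$, this family omits at most $\vep N/\ell$ paths of $\cP$.

Suppose it omits more. Run a depth-first search on the omitted paths, using two-edge links through vertices of $R_1$ that neither the chains nor the search have used before. A new path may be entered through either port, and the other port becomes its exit. A path pushed onto an empty stack is oriented arbitrarily. The chains and the search together use a set $U\subseteq R_1$ of at most $m$ vertices.

The stack is always a chain, so by maximality it holds fewer than $J$ paths. Hence in the search forest the subtrees of all the nodes have average size at most $J$. Discard the nodes whose subtree has more than $2J$ nodes. At least half of the nodes remain, and they split into complete subtrees with at most $2J$ nodes each. Call the union of the exits in one such subtree a \emph{piece}. Let $X$ be the union of all pieces, so that $|X|\ge\vep^2N/2$.

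If two paths belong to different subtrees, then one of them was finished while the other was still new. Therefore
\begin{equation}\label{eq:pieces}
\text{no vertex of $R_1\setminus U$ has open edges to two different pieces.}
\end{equation}

At least $\eta d|X|$ edges of $Q^d$ join $X$ to $R_1$. Call such an edge \emph{crowded} if its end in $R_1$ has at least $\zeta d/8$ neighbours in the piece containing its other end. For a piece $S$, at most $8|S|/\zeta$ vertices have that many neighbours in $S$. Since $|S|\le2J\ell$, (H1) shows that $S$ meets only $O(|S|\log d)$ crowded edges. So for large $d$ at least $\eta d|X|/2\ge2\zeta dN$ of the edges are uncrowded. It follows that at least $\zeta N$ vertices of $R_1$ meet at least $\zeta d$ uncrowded edges.

Colour the pieces independently and uniformly with two colours. Consider a vertex of $R_1$ with $t\ge\zeta d$ uncrowded edges. The number of these edges leading to the first colour has mean $t/2$ and variance at most $t\zeta d/32$. By Chebyshev's inequality, with probability at least $1/2$ each colour receives at least $t/4$ of them. Hence for some colouring, the two colour classes form a rich pair. Then \eqref{eq:rich} contradicts \eqref{eq:pieces}, and the claim is proved.

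Each chain gives an open path containing all non-port vertices of its $J$ members. These open paths cover at least $(f(c)-4\vep)N$ vertices. Cut them into paths of $\ell'=d^\kappa/\vep$ vertices, losing a fraction $O(1/d)$. Whp we obtain a family $\cP'$ of $m'\le N/d^\kappa$ disjoint open paths in $V_0\cup R_1$ with
\begin{equation}\label{eq:long}
m'\ell'\ge(f(c)-5\vep)N .
\end{equation}

\medskip\noindent\textbf{Step III: routes into the subcube.}
The open edges inside $Z$ contain a copy of $Q^{d-k}(\frac{c'}{d-k})$. Let $\cG$ be its largest component. Call $w$ \emph{good} if it has a neighbour $w'$ of label $\omega_2$ with $(0,w')\in\cG$. We show that each $w$ is good with probability $1-o(1)$, uniformly in $w$.

Let $\theta_t$ be the probability that $X^{c'}$ has at least $t$ particles. Consider the vertices $(0,w')$, where $w'$ ranges over the at least $\eta d$ neighbours of $w$ with label $\omega_2$. By the pairwise independence in Lemma~\ref{lem:local}, the fraction of them in components of size at least $t$ tends to $\theta_t\ge\theta$ in probability. By (H2) and vertex-transitivity, the expected fraction lying in such a component other than $\cG$ tends to $\theta_t-\theta$. By Markov's inequality, $w$ is good with probability at least $1-2(\theta_t-\theta)/\theta-o(1)$. Let $t\to\infty$. It follows that whp all but $o(N)$ vertices $(u,w)$ have $w$ good.

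For each $(u,w)\in V_0\cup R_1$ with $w$ good, fix such a neighbour $w'$. Fix also a \emph{route}, which steps to $(u,w')$ and then follows a shortest path to $(0,w')$. A route has at most $k+1$ edges. All of them meet $R_2$, so they are still unexposed.

Put $a=\lceil\vep N/\ell'\rceil$, and let $A$ be a union of $a$ ports of $\cP'$. Then $|A|\ge\vep^2N$. Each $w'$ is used by at most $2^kd$ routes, and routes with different $w'$ are disjoint. So at least $\vep^2N/(2^{k+1}d)$ disjoint routes start in $A$. Each is open with probability at least $d^{-k-1}$, independently.

For large $d$, Chernoff's bound shows that at least $N/d^{k+3}$ of these routes are open, except with probability $\exp(-N/(4d^{k+3}))$. There are at most $4^{m'}$ choices for $A$, and $\kappa>k+3$. So whp every such $A$ is the start of at least $N/d^{k+3}$ disjoint open routes.

\medskip\noindent\textbf{Step IV: the cycle.}
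We check the hypothesis of Lemma~\ref{lem:join} for $\cP'$, with $q=5d^{\gamma+1}$. Let $A$ and $B$ be unions of $a$ ports each, and let $|U|\le qm'$. By the choice of $\kappa$, for large $d$,
\[
|U|\le\tfrac14d^{-\gamma}N/d^{k+3}.
\]
So the open routes from $A$ that avoid $U$ end in a set $A^*\subseteq\cG\setminus U$ with $|A^*|\ge N/(2d^{k+3})$. Define $B^*$ in the same way.

Let $A_i$ be the set of vertices within distance $i$ of $A^*$ in $\cG-U$. As long as $|A_i|\le|\cG|/2$, (H2) gives
\[
|A_{i+1}|\ge(1+d^{-\gamma})|A_i|-|U|\ge(1+\tfrac12d^{-\gamma})|A_i| .
\]
Hence $|A_i|>|\cG|/2$ for $i=2d^{\gamma+1}$, and the same is true for $B^*$. So $A^*$ and $B^*$ are joined in $\cG-U$ by a path with at most $4d^{\gamma+1}$ edges. Together with two routes, this path yields a link from $A$ to $B$. The link has at most $q$ inner vertices, all in $(Z\cup R_2)\setminus U$.

By Lemma~\ref{lem:join} and \eqref{eq:long}, whp
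\[
L\left(Q^d\left(\tfrac cd\right)\right)\ge(m'\ell'-4a\ell')(1-2\vep)\ge(f(c)-12\vep)N .
\]
Since $\vep$ is arbitrary, the theorem follows.\qed

\end{document}
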